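\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,slashed}
\numberwithin{equation}{section}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Db}{\overline D}
\newcommand{\db}{\overline\partial}
\newcommand{\tb}{\overline\theta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Existence of supersymmetric type IIB backgrounds\\ with prescribed flux or superpotential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove existence theorems for ${\cal N}=1$ solutions of type IIB supergravity with 4--dimensional Poincar\'e invariance and two independent internal spinors. Locally, the supersymmetry conditions and Bianchi identities have no hidden integrability conditions. It follows that every complex 3--form is the value at a point of the flux of an exact solution, and that every holomorphic function is locally the D3--brane superpotential of one. On the cone over any compact Sasaki--Einstein 5--manifold we reduce the marginal deformation problem to one scalar equation, and solve it for every polystable superpotential at small finite coupling. This gives smooth $AdS_5$ backgrounds, including those for the general Leigh--Strassler superpotential.
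\end{abstract}

\section{Introduction}

Both compactifications and the gauge/gravity correspondence rely on knowing which fluxes are compatible with supersymmetry. In the most familiar type IIB vacua the 3--form flux $G$ must be $(2,1)$ and primitive \cite{GKP}. Dall'Agata \cite{D} showed that this is a feature of the spinor Ansatz. He introduced the type D Ansatz
\begin{equation}
\epsilon=a\,\varepsilon\otimes\eta_-+\varepsilon^*\otimes(b\,\eta_++c\,\chi_+)\,,\label{typeD}
\end{equation}
with $\eta,\chi$ orthonormal, derived the conditions on the resulting $SU(2)$ structure, and gave an example with $(0,3)$ flux.

These conditions were later written in terms of two pure spinors $\cZ$ and $T$ \cite{GMPT}. Tomasiello removed the Hodge star from them, and proposed this as a step towards existence theorems \cite{T}. The system is overdetermined, however, and writing it down does not show which of the allowed fluxes really occur. Exact solutions have been obtained from isometries, dualities or special fibrations \cite{PW,LM,special}, and the recent existence theorems of \cite{FG} concern $SU(3)$ structures of cohomogeneity one. Without such assumptions one has the first orders of perturbation theory \cite{GP,AKY}.

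In this paper we solve the local existence problem. By a solution we always mean a supersymmetric solution of all source--free Bianchi identities and field equations.

\medskip\noindent{\bf Theorem 1.} {\it Any values at a point $p$ of the fields, the fluxes and a spinor (\ref{typeD}) with $ac\neq0$ which satisfy the dilatino and external gravitino equations are attained by an analytic solution near $p$. In particular, for given metric and dilaton/axion at $p$, every complex 3--form occurs as $G(p)$.}

\medskip\noindent{\bf Theorem 2.} {\it Let $\Omega=dz^1\wedge dz^2\wedge dz^3$ and let $W$ be any holomorphic function near $p\in\mathbb C^3$, possibly with a critical point at $p$. There is an analytic solution near $p$ with $\cZ=\Omega+dW$ and any prescribed compatible value of $T(p)$.}

\medskip
Here $W$ is the superpotential of a probe D3--brane \cite{Mar1}. We also show that, where the spinors are independent, any solution of the pure spinor equations to finite order at a point extends to an exact one.

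We then turn to a global problem. Let $Y$ be a compact Sasaki--Einstein 5--manifold whose cone has holomorphic volume form $\Omega$. Let $K$ be the connected group of isometries of the cone preserving $\Omega$, and $V$ the space of holomorphic functions of scaling weight 3. One calls $W\in V$ polystable if its $K^{\mathbb C}$--orbit is closed.

\medskip\noindent{\bf Theorem 3.} {\it For every polystable $W\in V$ and all sufficiently small real $t$ there is a smooth warped $AdS_5\times Y$ solution with $\cZ=\Omega+t\,dW$.}

\medskip
This last statement is predicted by field theory \cite{LS,Green}. It is known explicitly for deformations generated by two commuting isometries \cite{LM}, and the obstructions were interpreted as moment maps in \cite{AGGPW}. The closest result is that of Ashmore, Petrini, Tasker and Waldram \cite{APTW}. They solve part of the conditions explicitly and argue for the rest by continuity, applying the Kempf--Ness picture formally to an infinite--dimensional space. We give a proof by a different route. It starts from the transverse geometry of Gabella and Sparks \cite{GS}, which we write in a form that stays regular where $dW=0$. The new step is that on compact $Y$ their system reduces to one scalar equation.

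Section 2 reviews the supersymmetry conditions and derives an identity among them. Section 3 analyzes their integrability and proves Theorems 1 and 2. Section 4 constructs the solutions of Theorem 3, and section 5 contains some comments. An integral identity is proved in the appendix.

\section{Supersymmetry conditions and pure spinors}

\subsection{Preliminaries}

We use the string frame metric $e^{2A}g_{\rm Mink}+g_6$ and the conventions of \cite{Mar2}, where the $B$--field is included in the polyforms. The Mukai pairing is $\langle\ ,\ \rangle$. An odd nondegenerate pure spinor $\cZ$ defines a generalized almost complex structure $\cJ$, and splits the polyforms into its eigenbundles $U_j$, $-3\le j\le3$, with $\cZ\in U_3$. The bundle $U_j$ pairs only with $U_{-j}$. If $d\cZ=0$, then $d=D+\Db$, where $D$ raises $j$ by one and $\Db$ lowers it \cite{Gu}. In that case $d^{\cJ}\equiv[d,\cJ\cdot]=i(\Db-D)$ and $dd^\cJ=2iD\Db$.

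An even pure spinor $T$ is compatible with $\cZ$ if it lies in $U_0$ and the pair defines a positive metric. The pair then determines $g_6$, $B$, the dilaton, two internal spinors of equal norm, and $e^{6A}=|\langle\cZ,\overline\cZ\rangle/\langle T,\overline T\rangle|$. The two spinors are independent exactly where the 1--form part $\cZ_1$ is nonzero. For spinors of equal norm, supersymmetry and the Bianchi identities are equivalent to \cite{GMPT,T}
\begin{equation}
d\cZ=0\,,\qquad d(e^{2A}\im T)=0\,,\qquad dd^\cJ\re T=0\,.\label{susy}
\end{equation}
The RR flux is $d^\cJ\re T$ up to a conventional sign, and the remaining field equations follow \cite{integr}.

Set $\rho=e^{2A}\im T$. The imaginary parts of nondegenerate pure spinors form an open set, on which the real part $\hat\rho$ is locally an analytic, equivariant function of $\rho$, with $\delta\langle\hat\rho,\rho\rangle=2\langle\hat\rho,\delta\rho\rangle$ \cite{H}. For fixed $\cZ$ we may therefore take as unknown a form $\rho$ in an open subset of the 20--dimensional real part of $U_0$. We call such $\rho$ admissible. Then
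\begin{equation}
\re T=\Phi(\rho)\equiv2\left|\frac{\langle\hat\rho,\rho\rangle}{\langle\cZ,\overline\cZ\rangle}\right|\hat\rho\,,\qquad
\delta\langle\Phi(\rho),\rho\rangle=4\langle\Phi(\rho),\delta\rho\rangle\,,\label{Phi}
\end{equation}
and the equations left to solve are $d\rho=0$ and $D\Db\Phi(\rho)=0$.

\subsection{Spinor Ansatz and algebraic constraints}\label{alg}

Write (\ref{typeD}) as $\epsilon=\varepsilon\otimes\zeta_1+\varepsilon^*\otimes\zeta_2^*$, and take real antisymmetric $\gamma$ matrices as in \cite{D}. The dilatino and external gravitino equations, (3.5) and (3.12) of \cite{D}, have the form
\begin{equation}
\slashed P\zeta_2=c_1\slashed G\zeta_1\,,\quad \slashed P\zeta_1^*=c_2\slashed G\zeta_2^*\,,\quad
\slashed u_-\zeta_1=c_3\slashed G\zeta_2\,,\quad \slashed u_+\zeta_2^*=c_4\slashed G\zeta_1^*\,.\label{algeq}
\end{equation}
The $c_i$ are nonzero factors and $P$ is the complex dilaton/axion field strength. The real 1--forms $u_\pm$ are independent combinations of the 5--form flux and the gradient of the Einstein frame warp factor.

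Let us show that (\ref{algeq}) can be solved for any $G$. For a chiral spinor $\zeta\neq0$, the map $u\mapsto\slashed u\zeta$ is injective on real 1--forms. It is thus onto the complex 3--dimensional space of spinors of opposite chirality annihilated by $\zeta^T$. Next, $\slashed P\zeta_2=\slashed P\zeta_1^*=0$ implies $\zeta_1^\dagger\{\slashed P,\gamma^m\}\zeta_2=0$, and so $P=0$ if $\zeta_1^\dagger\zeta_2\neq0$. In that case $P\mapsto(\slashed P\zeta_2,\slashed P\zeta_1^*)$ is onto the product of two such spaces. Since $\slashed G$ is symmetric, (\ref{algeq}) is then solvable for $P$ and $u_\pm$ precisely when
\begin{equation}
\zeta_1^T\slashed G\zeta_2=\zeta_1^T\slashed G^*\zeta_2=0\,.\label{two}
\end{equation}

The covectors $\zeta_1^T\slashed G$ and $\zeta_1^T\slashed G^*$ on $\mathbb C^4$ are holomorphic in $\zeta_1$. Let $\ell(\zeta_1)$ be the wedge product of a maximal generically independent subset of them. The polynomial $\zeta_1^\dagger\wedge\ell(\zeta_1)$ is not identically zero, as one sees by treating $\zeta_1$ and $\zeta_1^\dagger$ as independent variables. Hence for generic $\zeta_1$ the solutions $\zeta_2$ of (\ref{two}) form a space of dimension at least two which is not orthogonal to $\zeta_1$. It contains a spinor neither parallel nor orthogonal to $\zeta_1$. Every $G$ therefore belongs to a solution of (\ref{algeq}) with $abc\neq0$.

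\subsection{A gauge symmetry and its identity}

Let $d\cZ=0$. For a real function $g$, split $dg\wedge{}=\theta_g+\tb_g$, with $\theta_g=[D,g]$ and $\tb_g=[\Db,g]$. These operators are Clifford multiplications by generalized vectors. They square to zero and anticommute. From $d^2=0$ we get $\{D,\theta_g\}=\{\Db,\tb_g\}=0$ and
\begin{equation}
\Theta_g\equiv i\{D,\tb_g\}=-i\{\Db,\theta_g\}=\left\{d,\tfrac i2(\tb_g-\theta_g)\right\}\,.\label{Theta}
\end{equation}
Thus $\Theta_g$ commutes with $D$ and $\Db$. It is the sum of a Lie derivative along a real vector field $v_g$ and a $B$--field gauge transformation. Since $v_g(g)=\{\frac i2(\tb_g-\theta_g),\theta_g+\tb_g\}=0$, we have $v_g(g')=-v_{g'}(g)$, and $\Theta_g$ commutes with $g$, $\theta_g$ and $\tb_g$. On a closed section $\chi$ of $U_j$,
\begin{equation}
\Theta_g\chi=iD\Db(g\chi)\,,\qquad\hbox{and in particular}\quad\Theta_g\cZ=0\,.\label{closed}
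\end{equation}

Now let $\rho$ be closed and admissible, and let $g$ have compact support. Under $\delta\rho=\Theta_g\rho$ the top form $\langle\Phi(\rho),\rho\rangle$ changes by a Lie derivative. By (\ref{Phi}) and (\ref{closed}), $\int\langle\Phi(\rho),iD\Db(g\rho)\rangle=0$. Integrating by parts, and using that $g$ is arbitrary, we find
\begin{equation}
\langle iD\Db\Phi(\rho),\rho\rangle=0\qquad\hbox{whenever}\quad d\rho=0\,.\label{Noether}
\end{equation}

\section{Analysis of integrability}

In this section $\cZ$ is closed and analytic near $p$, and $O(n)$ denotes a quantity vanishing to order $n$ at $p$.

\subsection{Potentials}

Fix real analytic sections $\rho_*$, $X_*$ of $U_0$ with $d\rho_*=0$, $D\Db X_*=0$ and $\rho_*(p)$ admissible. We look for a real $\alpha\in U_0$ and a complex $\nu\in U_{-1}$ such that
\begin{equation}
S\equiv\Phi(\rho)-X_*-D\nu-\Db\overline\nu=0\,,\qquad\rho=\rho_*+iD\Db\alpha\,.\label{S}
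\end{equation}
Any solution of (\ref{S}) solves (\ref{susy}). To have a uniform order we write $\nu=\partial\tilde\nu/\partial x^1$ in an analytic frame. Then (\ref{S}) consists of 20 second order equations for $u=(\alpha,\tilde\nu)$. By (\ref{Noether}) they obey, for every $u$,
\begin{equation}
\langle iD\Db S,\rho\rangle=0\,.\label{Sid}
\end{equation}
We will show that this identity accounts for all their compatibility conditions.

\subsection{The symbol}

Split a real covector into its raising and lowering parts, $k=k_++k_-$. The symbol of (\ref{S}) is
\[
\mathsf P(k)(\alpha,\tilde\nu)=\Phi'(ik_+k_-\alpha)-k_1(k_+\tilde\nu+{\rm c.c.})\,.
\]
For $k_1\neq0$ the second term spans the real part $N$ of $k_+U_{-1}+k_-U_1$. The form $\langle\Phi'\cdot,\cdot\rangle$ is a Hessian by (\ref{Phi}), and so is symmetric. We will see shortly that the annihilator $N^\perp$ is the real part of $k_+k_-U_0$. The annihilator of the image of $\mathsf P(k)$ is therefore
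\begin{equation}
\{\delta\rho\in N^\perp:\ \Phi'(\delta\rho)\in N\}\,.\label{coker}
\end{equation}

Computing it is a problem in Clifford algebra, so we may use any $O(6,6)$ frame. Up to irrelevant scales we take $\cZ=\Omega$ and $T=e^{iJ}$, with $J$ the flat K\"ahler form. The null vector $k$ has components of equal length in the two eigenspaces of the generalized metric. Using $U(3)\times U(3)$ we can thus set $k_+=dz^1$ and $k_-=d\overline z^1$, and the residual $U(2)\times U(2)$ restores the phase of $T$.

Write $J=J_1+j$, with $J_1=\frac i2dz^1\wedge d\overline z^1$. Now $U_0=\oplus_q\Lambda^{q,q}$, the space $N$ consists of the forms whose restriction to $z^1=0$ vanishes, and $N^\perp$ consists of the multiples of $J_1$, as claimed. The general variation of $T$ is $(t_1+it_2+B+iC)\wedge e^{iJ}$, with real numbers $t_i$ and real $(1,1)$--forms $B$, $C$. It gives $2\delta A=-\frac13(2t_1+{\rm tr}_JC)$ and, up to 6--forms,
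\begin{align*}
\delta\Phi&=t_1+(B-t_2J)-(\tfrac12t_1J^2+C\wedge J)\,,\\
\delta\rho&=t_2+\big((2\delta A+t_1)J+C\big)+(B\wedge J-\tfrac12t_2J^2)\,.
\end{align*}

We impose (\ref{coker}) degree by degree. The 0--forms give $t_1=t_2=0$. The 2--form in $\delta\rho$ gives $C=c_0J_1-2\delta A\,J$. The 4--form in $\delta\Phi$ then gives $\delta A=0$, so that ${\rm tr}_JC=0$ and $C=0$. The 2--form in $\delta\Phi$ gives $B=b_0J_1+(dz^1\wedge\overline\xi+{\rm c.c.})$, with $\xi$ a 1--form on $z^1=0$. The 4--form in $\delta\rho$ gives $\xi\wedge j=0$, so $\xi=0$. Only $B=b_0J_1$ survives, and it does satisfy both conditions. Hence (\ref{coker}) is the line spanned by
\begin{equation}
q(k)=ik_+k_-\rho\,.
\end{equation}
Up to sign, pairing with $q(k)$ is the symbol of (\ref{Sid}).

The 20 components of $q(k)$ are real quadratic polynomials in $k$, and they have no common factor. A linear factor is excluded because $q(k)\neq0$ for real $k\neq0$. A quadratic factor would make $q(k)$ proportional to a fixed polyform. As $k\wedge q(k)=0$ for all $k$, this would be a 6--form, which is a pure spinor. But in the frame above $q=2J_1\wedge j$, which is not pure.

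\subsection{Formal integrability}

A polynomial row vector annihilating $\mathsf P(k)$ is a rational multiple of $q(k)$. Since $q$ has no common factor, it is a polynomial multiple. Let $\mathcal H_l$ denote the homogeneous polynomials of degree $l$ in $x$, with $\mathcal H_l=0$ for $l<0$. The dual statement is that
\begin{equation}
\mathcal H_{l+2}\otimes\{u\}\ \xrightarrow{\ \mathsf P(\partial)\ }\ \mathcal H_l\otimes\mathbb R^{20}\ \xrightarrow{\ q(\partial)\ }\ \mathcal H_{l-2}\longrightarrow0\label{exact}
\end{equation}
is exact for all $l\ge0$. This holds with coefficients frozen at any point and any admissible $\rho$, whether or not $\cZ_1$ vanishes there. So all prolonged symbols have constant rank. The case $l=0$ shows that $S=0$ is a fibred submanifold of the 2--jet bundle.

Suppose that $S=O(l)$ for some $u$, with $l\geq1$, and let $S_l$ be the term of degree $l$. The lowest term of (\ref{Sid}) gives $q(\partial)S_l=0$. By (\ref{exact}), $S_l=\mathsf P(\partial)w$ with $w$ of degree $l+2$. Replacing $u$ by $u-w$ gives $S=O(l+1)$. Thus each prolongation of (\ref{S}) projects onto the previous one.

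These two properties are the definition of formal integrability. Goldschmidt's theorem \cite{Gold} states that an analytic, formally integrable system has a local analytic solution through every point of every prolongation. Applying it to the $(n+2)$--jet of $u=0$, we obtain for all $n\ge0$:
\begin{equation}
\begin{gathered}
\hbox{if }\ \Phi(\rho_*)-X_*=O(n+1)\,,\ \hbox{ then (\ref{susy}) has an analytic solution}\\
\hbox{with the given $\cZ$ and }\ \rho=\rho_*+O(n+1)\,.
\end{gathered}\label{local}
\end{equation}

\subsection{Prescribing the flux or the superpotential}

We need the generalized Darboux theorem \cite{Gu} in the analytic category, so we recall the argument. Where $\cZ_1\neq0$, a closed $\cZ$ is $dz\wedge e^{\varsigma}$ with $dz\wedge d\varsigma=0$. On the leaves $z={\rm const}$, the form $\im\varsigma$ is symplectic, and we choose coordinates in which it is a constant $\omega_0$. An exact $B$--transform removes $\re\varsigma$ along the leaves. Closure then gives $\varsigma=i\omega_0+d\overline z\wedge dg$ modulo $dz$, for some function $g$. The closed real form $d\overline z\wedge dg+{\rm c.c.}$ removes the last term, leaving $\cZ=dz\wedge e^{i\omega_0}$. All steps preserve analyticity, and in this frame $U_j$, $D$ and $\Db$ have constant coefficients.

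Consider now a smooth compatible pair with $\cZ_1(p)\neq0$ such that, for some $n\geq1$,
\begin{equation}
d\cZ=O(n)\,,\qquad d\rho=O(n)\,,\qquad dd^\cJ\re T=O(n-1)\,.\label{jet}
\end{equation}
These are conditions on its $n$--jet. Write $\cZ=\cZ_1\wedge e^\varsigma$. The degree $n$ Taylor polynomial of $\cZ_1$ is closed, say $dz$. In coordinates which include $z,\overline z$, the degree $n$ Taylor polynomial of $\varsigma$ obeys $dz\wedge d\varsigma=0$ exactly. So there is a closed analytic pure spinor with the same $n$--jet as $\cZ$. In its Darboux frame let $\rho_*$ and $X_*$ be the degree $n$ Taylor polynomials of $\rho$ and $\re T$. They lie in $U_0$, and (\ref{jet}) gives $d\rho_*=D\Db X_*=0$ exactly. By (\ref{local}), {\it every $n$--jet satisfying (\ref{jet}) with $\cZ_1(p)\neq0$ is the $n$--jet of an analytic solution.}

To prove Theorem 1, take data at $p$ satisfying (\ref{algeq}), with $\zeta_1,\zeta_2$ independent. The two Majorana--Weyl parts of $\epsilon$ have equal norm when $\re\zeta_1^\dagger\zeta_2=0$. We can arrange this with the subgroup of $SL(2,\mathbb R)$ fixing the dilaton/axion at $p$, which multiplies $\epsilon$ by a phase. We undo this symmetry at the end.

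Define the first derivatives of the spinors at $p$ by the internal gravitino equation. All supersymmetry variations now vanish at $p$. The derivation of the pure spinor and norm equations in \cite{GMPT} is algebraic in the 1--jets of the fields. The spinor norms are therefore equal to first order, and we obtain a 1--jet of $(\cZ,T)$ which satisfies (\ref{jet}) with $n=1$, the last condition being empty. This jet extends to a solution. It determines $H$, the RR field strengths and the gradients of the dilaton and warp factor at $p$, while the value of the axion is an integration constant. The solution thus has the prescribed data. Together with section \ref{alg} this proves Theorem 1.

For Theorem 2, define the holomorphic bivector $\beta$ by $\iota_\beta\Omega=dW$, as in \cite{Gu,Wij}, and set $\sigma=\beta+\overline\beta$. Then
\begin{equation}
\cZ=\Omega+dW=e^{\iota_\sigma}\Omega\,,\qquad U_j=e^{\iota_\sigma}\bigoplus_{q-q'=j}\Lambda^{q,q'}\,.\label{beta}
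\end{equation}
By (\ref{local}) with $n=0$, it is enough to extend any real element of $U_0|_p$ to a closed analytic section, since such sections can serve as both $\rho_*$ and $X_*$. If $dW(p)\neq0$ we take a constant section in the Darboux frame. If $dW(p)=0$ and $\alpha=O(2)$, then $iD\Db\alpha=i\partial\db\alpha$ at $p$. This takes all values in the real part of $\oplus_{q\ge1}\Lambda^{q,q}$. The remaining direction is given by the constant function 1, which lies in $U_0$. This proves Theorem 2.

\section{Solutions}

\subsection{Cones and the type B limit}

Let $r$ be the radius of the Calabi--Yau cone over $Y$, and $E$ the holomorphic Euler vector, so that $E+\overline E=r\partial_r$ and $L_E\Omega=3\Omega$. A form is basic if it is annihilated by $\iota_E$, $\iota_{\overline E}$, $L_E$ and $L_{\overline E}$. We set
\[
\eta_0=\tfrac i2(\db-\partial)\log r^2\,,\qquad\omega=d\eta_0\,,\qquad\Delta g=2\,\omega\wedge i\partial\db g/\omega^2\,.
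\]
The form $r^6\omega^2$ is a constant multiple of $\iota_{\overline E}\iota_E(\Omega\wedge\overline\Omega)$. For a basic 4--form, $\int$ means $\int_Y\eta_0\wedge$, and it vanishes on differentials of basic forms.

We use the following standard facts \cite{Sas}, valid also for irregular $Y$. Hodge theory and the K\"ahler identities hold for basic forms. The basic cohomology groups $H^1$, $H^3$ and $H^{0,2}$ vanish. The kernel of $\Delta+3$ on real basic functions consists of the potentials $h_x=-\eta_0(x)$ of the vector fields $x\in\mathfrak k={\rm Lie}\,K$, which satisfy $dh_x=\iota_x\omega$.

For $W\in V$ we take $\cZ$ as in (\ref{beta}). The bivector $\beta$ is invariant under $E$ and $\overline E$. The operator $\iota_E$ lowers the degree $j$, while $L_E$ preserves it. Hence
\begin{equation}
\{D,\iota_E\}=L_E\,,\quad\{\Db,\iota_E\}=0\,,\quad\{\iota_E,\theta_g\}=Eg\,,\quad\{\iota_E,\tb_g\}=0\,.\label{iE}
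\end{equation}
Define the $(1,0)$ vector $w_g$ by $\iota_{w_g}=[\iota_\beta,dg\wedge]$. Conjugating with $e^{\iota_\sigma}$ gives $\theta_g=\partial g\wedge{}+\iota_{w_g-\overline w_g}$, and so
\begin{equation}
\Theta_g=i\partial\db g\wedge{}+L_{v_g}\,,\qquad v_g=i(\overline w_g-w_g)\,.\label{Thetaex}
\end{equation}
When $Eg$ is constant, $v_g$ commutes with $E$ and $\overline E$, and $\Theta_g$ preserves basic forms.

On even basic forms we have the transverse Mukai pairing
\[
(\chi,\chi')=\chi_2\wedge\chi_2'-\chi_0\chi_4'-\chi_4\chi_0'\,,
\]
which obeys $L_{v_g}(\chi,\chi')=(\Theta_g\chi,\chi')+(\chi,\Theta_g\chi')$. By (\ref{beta}), a real even basic form lies in $U_0$ exactly when
\begin{equation}
\chi_2^{0,2}=\iota_\beta\chi_4\,.\label{U0}
\end{equation}
Pointwise these forms are isometric to $\Lambda^0\oplus\Lambda^{1,1}\oplus\Lambda^4$, on which the pairing has signature $(2,4)$.

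For $W=0$ the known type B solution $AdS_5\times Y$ has $e^{2A}=r^2$ and $T=e^{iJ}$, with $J=r^{-2}i\partial\db r^2$. The transverse part of $T$ is $e^{i\omega}$. Its real part $1-\frac12\omega^2$ is closed, and its imaginary part is obtained from the real part by applying $\Theta_{\log r^2}$. We now extend this pattern to $W\neq0$.

\subsection{Reduction to one scalar equation}

Let $\varphi$ be a real basic function, and set $m=\frac12e^{-3\varphi}\omega^2$. Let $\gamma$ be the unique basic $(0,1)$--form with
\begin{equation}
\db\gamma=-\iota_\beta m\,,\qquad\db^*\gamma=0\,.\label{gamma}
\end{equation}
With $\lambda=d(\gamma+\overline\gamma)$, the form $\psi=1+\lambda-m$ is closed and lies in $U_0$. We define in turn
\begin{equation}
\mu=(\psi,\psi)\,,\qquad e^{3s}\mu=r^6\omega^2\,,\qquad\psi'=\Theta_s\psi\,,\qquad f\mu=(\psi',\psi')\,.\label{defs}
\end{equation}
We take $\varphi$ and $W$ small, so that $\mu$ and $f$ are positive. Note that $Es=1$. From now on $\theta$, $\Theta$ and $v$ without a subscript refer to $s$, and a prime denotes the action of $\Theta$.

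Since $\Theta_g\cZ=0$, the vector $v_g$ preserves $\Omega\wedge\overline\Omega$. If $Eg$ is constant it also preserves $e^{3s}\mu$, so that
\begin{equation}
L_{v_g}\mu=-3v_g(s)\,\mu=3v(g)\,\mu\,.\label{div}
\end{equation}
In particular $2(\psi,\psi')=L_v\mu=0$. The form $\Psi=f\psi+if^{1/2}\psi'$ is then null, and in four dimensions a null chiral spinor is pure. Put $\Pi=i\theta\tb$, a real element of $\mathfrak{so}(6,6)$ whose square vanishes on forms. Our Ansatz is
\begin{equation}
T=\exp(if^{-1/2}\Pi)\Psi=(f\psi-\Pi\psi')+if^{1/2}(\psi'+\Pi\psi)\,.\label{T}
\end{equation}
This is a pure spinor in $U_0$. It is scale invariant and close to the type B one, so it defines a positive metric. From (\ref{iE}),
\[
|\iota_{\overline E}\iota_E\langle T,\overline T\rangle|=2f^{-1/2}(\Psi,\overline\Psi)=4f^{3/2}\mu\,.
\]
Comparing with (\ref{defs}) gives $e^{2A}=e^sf^{-1/2}$, up to a constant that we absorb in the Minkowski coordinates.

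For closed $\chi\in U_0$, the relations (\ref{Theta}) give
\[
iD\Db(e^s\chi)=e^s(\Pi\chi+\chi')\,,\qquad iD\Db(\Pi\chi)=-\chi''\,.
\]
The first formula shows that $e^{2A}\im T=iD\Db(e^s\psi)$ is closed. By the second, the only condition in (\ref{susy}) still to be imposed is the vanishing of
\begin{equation}
\cE\equiv iD\Db\re T=\Theta_f\psi+\psi'''\,.\label{E}
\end{equation}
Where $dW\neq0$ this corresponds to the third order equation of \cite{GS}.

The real basic form $\cE\in U_0$ has six components, while we have only one unknown function. Two properties resolve this mismatch.

First, $\cE$ is orthogonal to $\psi$. Differentiating $(\psi,\psi')=0$ and $(\psi',\psi')=f\mu$ along $v$ gives
\[
(\psi,\psi'')=-f\mu\,,\qquad(\psi',\psi'')=\tfrac12v(f)\mu\,,\qquad(\psi,\psi''')=-\tfrac32v(f)\mu\,.
\]
On the other hand (\ref{div}) gives $(\psi,\Theta_f\psi)=\frac32v(f)\mu$. Thus $(\psi,\cE)=0$.

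Second, $\cE$ is the differential of a basic form. We have $\Theta_f\psi=d(i\Db(f\psi))$. Moreover $s-\log r^2$ is basic, so (\ref{Thetaex}) shows that $\Theta$ acts on basic cohomology as multiplication by $\omega$. Since $\omega^3=0$, the form $\psi'''$ is exact too. Consequently
\begin{equation}
\int(\psi',\cE)=0\,,\qquad\int(\cE,\cE)=0\,.\label{ints}
\end{equation}

Define $\cF(\varphi,W)=(\psi',\cE)/\omega^2$. The forms $\psi$ and $\psi'$ span a positive plane, so their orthogonal complement in $U_0$ is negative definite. The second integral in (\ref{ints}) then says that the component of $\cE$ in this complement has the same $L^2$ norm as its component along $\psi'$. Therefore, uniformly for small data,
\begin{equation}
\|\cE\|_{L^2}\le{\rm const}\,\|\cF\|_{L^2}\,.\label{bound}
\end{equation}

To make $\cF$ explicit, set $\varpi=i\partial\db s+L_v\lambda$. The pairing is invariant under $e^{-\lambda}\wedge$, and $e^{-\lambda}\Theta e^{\lambda}=\varpi\wedge{}+L_v$. Hence
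\begin{equation}
e^{-\lambda}\psi=1-\tfrac12\mu\,,\qquad e^{-\lambda}\psi'=\varpi\,,\qquad e^{-\lambda}\psi'''=L_v^2\varpi+\tfrac32L_v(\varpi^2)\,.\label{frame}
\end{equation}
We conclude that {\it (\ref{T}) solves all of (\ref{susy}) if and only if}
\begin{equation}
\cF\,\omega^2=\varpi\wedge\left(i\partial\db f+L_{v_f}\lambda+L_v^2\varpi\right)=0\,,\qquad f=\varpi^2/\mu\,.\label{master}
\end{equation}

Let us check that such a solution has the symmetries of $AdS_5$. The spinor $T$ is annihilated by $\iota_E+f^{-1/2}\tb$ and by $\iota_{\overline E}-f^{-1/2}\theta$. One lowers $j$ and the other raises it, so they lie in opposite eigenspaces of the generalized metric. The same is then true of their real parts, which are proportional to $r\partial_r\pm f^{-1/2}ds$. These eigenspaces are the graphs of $B\pm g_6$. It follows that $\iota_{r\partial_r}B=0$ and $g_6(r\partial_r,\cdot)=f^{-1/2}ds$, so that
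\begin{equation}
g_{10}=f^{-1/2}\left(e^sg_{\rm Mink}+\tfrac12ds\otimes ds\right)+g_Y\,.
\end{equation}
The internal fields are scale invariant because $T$ and $\cJ$ are. Finally, $\iota_{r\partial_r}\re T=i(\theta-\tb)\psi'$, which is annihilated by $\Db-D$ because of (\ref{Theta}). By (\ref{iE}) the internal RR flux then has no radial leg. The background is a warped product $AdS_5\times Y$.

\subsection{Smooth backgrounds with a polystable superpotential}

We solve (\ref{master}) by reduction to a finite--dimensional moment map problem, a strategy familiar from K\"ahler geometry \cite{Sz}.

For large $l$, $\cF$ is a smooth $K$--equivariant map from a neighbourhood of zero in $H^{l+4}\times V$ to $H^l$, where $H^l$ now denotes the Sobolev space of basic functions. It has zero mean by (\ref{ints}). At $W=0$ we have $\lambda=v=0$, $\varpi=\omega+i\partial\db\varphi$ and $f=e^{3\varphi}\varpi^2/\omega^2$. The linearization in $\varphi$ at the origin is therefore
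\begin{equation}
\tfrac12\Delta(\Delta+3)\,.\label{lin}
\end{equation}
By the implicit function theorem there is, for small $W$, a unique small $\varphi(W)$ orthogonal to the kernel of (\ref{lin}) such that $\cF(\varphi(W),W)\in\ker(\Delta+3)$. What remains is the equivariant obstruction
\[
\kappa(W)\in\mathfrak k^*\,,\qquad\kappa(W)(x)=\int h_x\,\cF(\varphi(W),W)\,\omega^2\,.
\]

Let us compute its leading term. Denote by $v_W$ the vector $v_{\log r^2}$. Its $(1,0)$ part is complex linear in $W$, and it preserves $\omega^2$. Applying (\ref{U0}) to $\Theta_{\log r^2}\,\omega=\omega^2+L_{v_W}\omega$ gives
\begin{equation}
(L_{v_W}\omega)^{0,2}=\iota_\beta\omega^2\,.\label{Lv}
\end{equation}
At $\varphi=0$ the exact form $2\lambda+L_{v_W}\omega$ is thus of type $(1,1)$. It is also primitive, because $\db^*\gamma=0$. An exact anti--selfdual form vanishes, so $\lambda=-\frac12L_{v_W}\omega$.

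Write $y=(L_{v_W}\omega)^2/\omega^2=-\omega\wedge L_{v_W}^2\omega/\omega^2$. Choose $\varphi$ of order $W^2$ so that $\mu=\omega^2+O(W^3)$. Then (\ref{master}) gives
\[
f=1+y+O(W^3)\,,\qquad\cF=\tfrac12\Delta y-y+O(W^3)\,.
\]
It follows that $\varphi(W)=O(W^2)$. Passing from our choice to $\varphi(W)$ changes $\cF$, to this order, by an element of the image of (\ref{lin}), which does not contribute to $\kappa$.

A primitive 2--form $\xi$ obeys $\iota_x\omega\wedge\iota_v\omega\wedge\xi=-\frac12\xi(x,v)\,\omega^2$. With $v=v_W$, two integrations by parts then give
\[
\int h_x(L_v\omega)^2=-\int\iota_x\omega\wedge\iota_v\omega\wedge L_v\omega
=\tfrac12\int(L_v\omega)(x,v)\,\omega^2=\tfrac12\int\omega([x,v],v)\,\omega^2\,.
\]
Using $\Delta h_x=-3h_x$ and $[x,v_W]=v_{xW}$ we arrive at
\begin{equation}
\kappa(W)(x)=-\frac54\int\omega(v_{xW},v_W)\,\omega^2+O(W^3)\,.\label{moment}
\end{equation}
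The transverse $L^2$ norm of $v_W$ defines a $K$--invariant Hermitian form on $V$. It is positive definite: if $\iota_{v_W}\omega=0$, then (\ref{Lv}) makes the transverse part of $\beta$ vanish, and $3W=\iota_\beta\iota_E\Omega=0$. The leading term of (\ref{moment}) is a nonzero multiple of the moment map for this Hermitian form.

We also need to control $\kappa$ along the stabilizer of $W$, where the moment map gives no information. Let $xW=0$. By uniqueness $\varphi(W)$, and hence $\psi$, is invariant under $x$. The form $\iota_x\psi$ is then closed, and equals $-d(h_x\omega)+O(W)$. By the vanishing of the basic cohomology groups listed above, it is the differential of a real basic form
\[
\chi=-h_x\omega+O(W)\in\Lambda^0\oplus\Lambda^{1,1}\subset U_0\,.
\]
We prove in the appendix that $\int(\chi,\cE)=0$. Hence $\kappa(W)(x)=\int(\chi+h_x\psi',\cE)$. Since $\psi'=\omega+O(W)$, the bound (\ref{bound}) gives
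\begin{equation}
|\kappa(W)(x)|\le{\rm const}\,|x|\,|W|\,|\kappa(W)|\qquad\hbox{if}\quad xW=0\,.\label{stab}
\end{equation}

Now let $W$ be polystable. By the Kempf--Ness theorem \cite{KN}, applied to the finite--dimensional space $V$, its orbit contains a zero $W_0$ of the moment map. Let $\mathfrak s\subset\mathfrak k$ be the stabilizer of $W_0$, and decompose the centralizer of $\mathfrak s$ as $\mathfrak c=(\mathfrak c\cap\mathfrak s)\oplus\mathfrak p$. For $z\in\mathfrak p$ the function $te^{iz}W_0$ is invariant under $\mathfrak s$. By equivariance, its obstruction is determined by its restriction to $\mathfrak c$.

By (\ref{moment}), the map $(t,z)\mapsto t^{-2}\kappa(te^{iz}W_0)|_{\mathfrak p}$ extends smoothly to $t=0$ and vanishes at $(0,0)$. Its derivative in $z$ there is a nonzero multiple of the real part of the Hermitian product of $xW_0$ and $zW_0$, which is nondegenerate on $\mathfrak p$. So for small $t$ there is a $z(t)$ with $\kappa|_{\mathfrak p}=0$. For this value (\ref{stab}) gives $|\kappa|\le{\rm const}\,|t|\,|\kappa|$, and therefore $\kappa=0$ for small $t$.

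We have solved (\ref{master}). In transverse charts, (\ref{gamma}) and (\ref{master}) form a differential system for $(\gamma,\varphi)$. At the origin its symbol is triangular, with diagonal blocks those of $\db\oplus\db^*$ and $\frac12\Delta^2$. It is thus elliptic in the sense of Douglis and Nirenberg \cite{DN} for small data, and the solution is smooth. Pulling back by an element of $K^{\mathbb C}$, which preserves $\Omega$ and $E$, turns the superpotential into $tW$. This proves Theorem 3.

These backgrounds are of type D wherever $dW\neq0$, and there $G\neq0$. Otherwise (\ref{algeq}) would force the gradient of the warp factor to vanish.

Two cases are especially simple. For $Y=S^5$ the Leigh--Strassler superpotential
\[
W=\lambda_1\,z_1z_2z_3+\lambda_2\,(z_1^3+z_2^3+z_3^3)
\]
is invariant under cyclic permutations and under ${\rm diag}(1,e^{2\pi i/3},e^{4\pi i/3})$. No nonzero element of $\mathfrak{su}(3)$ is fixed by both. So $\kappa$ vanishes identically on this family, and we get solutions depending smoothly on $(\lambda_1,\lambda_2)$ in a full neighbourhood of the origin of $\mathbb C^2$. For the cone over the Fermat cubic surface, $K$ is trivial and $V$ consists of the linear functions on $\mathbb C^4$. Every small $W$ gives a solution, although the isometries needed in \cite{LM} are absent.

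\section{Comments}

The example of \cite{D} was meant to show that one more Hodge component of $G$ can be switched on. Theorem 1 completes this line of argument. For independent spinors, the Bianchi identities and field equations add no pointwise constraint to (\ref{algeq}), and once the spinors may be chosen freely there is no constraint on $G$ at all. The role of the Cartan--K\"ahler method here is the same as in the local construction of metrics with exceptional holonomy \cite{Bry}.

Theorems 1 and 2 are local. They do not produce compact vacua, which require sources, and they do not address the infrared behaviour of flows such as that of \cite{GP}. Theorem 3 is global but needs small coupling, and we have not proved that polystability is necessary. The reduction to (\ref{master}), on the other hand, uses smallness only to keep $\mu$, $f$ and the metric positive. It therefore gives a single equation on which the existence problem at large coupling can be posed.

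\appendix
\section{An integral identity}

Let $x\in\mathfrak k$ preserve $W$ and $\varphi$, and let $\chi\in U_0$ be real and basic with $d\chi=\iota_x\psi$. We show that $\int(\chi,\cE)=0$. This is an analogue of the vanishing of the Futaki invariant. Note that $x(s)=0$ and $[x,v]=0$. We set $\eta_s=\frac i2(\db-\partial)s$ and $\eta=\eta_s+\iota_v\lambda$, so that $d\eta=\varpi$.

Let $X$ be the $(1,0)$ part of $x$. It preserves $\cZ$ and $\overline\cZ$, so $\{D,\iota_X\}=L_X$ and $L_X\mu=-3X(s)\mu$. The $U_{-1}$ component of $d\chi=\iota_x\psi$ is $\Db\chi=\iota_X\psi$, whence $D\Db\chi=L_X\psi$. The operator $D\Db$ is skew for $\int(\ ,\ )$, and $\eta_s(x)=-iX(s)$. Therefore
\begin{equation}
\int(\chi,\Theta_f\psi)=-i\int f\,(L_X\psi,\psi)=-\frac i2\int fL_X\mu=-\frac32\int\eta_s(x)\,\varpi^2\,.\label{A1}
\end{equation}

For the other term of $\cE$ we use (\ref{frame}). The 0-- and 2--form parts $\chi_0$, $\tilde\chi_2$ of $e^{-\lambda}\chi$ satisfy $d\chi_0=\iota_x\lambda$ and $d\tilde\chi_2=-\frac12\iota_x\mu$. Since $L_v\mu=0$,
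\[
\int\tilde\chi_2\wedge L_v^2\varpi=\frac12\int\iota_x\mu\wedge\iota_vL_v\varpi=-\frac12\int v\big(\varpi(v,x)\big)\,\mu=0\,.
\]
What is left is
\begin{equation}
\int(\chi,\psi''')=-\frac32\int\chi_0\,L_v(\varpi^2)=\frac32\int\lambda(x,v)\,\varpi^2\,.\label{A2}
\end{equation}
Adding (\ref{A1}) and (\ref{A2}) gives $\int(\chi,\cE)=-\frac32\int\eta(x)(d\eta)^2$.

The 1--form $\xi=\eta-\eta_0$ is basic and invariant under $x$. Along $\eta_t=\eta_0+t\xi$ we have $d(\eta_t(x))=-\iota_xd\eta_t$, and so
\[
\frac d{dt}\int\eta_t(x)(d\eta_t)^2=\int\iota_x\big((d\eta_t)^2\wedge\xi\big)=0\,,
\]
because basic 5--forms vanish. At $t=0$ the integral is $-\int h_x\omega^2$, which is zero since $\Delta h_x=-3h_x$. This proves the identity.

\end{document}
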